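# A Weil-étale topology for number rings with finitely generated cohomology

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

The aim of this paper is to construct, for the ring of integers of any number field, a Grothendieck topology with all the properties at $s=0$ that Lichtenbaum asked of a Weil-étale topology. We also show that its generic point cannot be supplied by a locally compact group.

Let $F\subset\bar{\mathbb Q}$ be a number field with absolute Galois group $G_F$. Let $Y=\operatorname{Spec}O_F$, and let $\varphi:Y\to\bar Y$ adjoin the archimedean places. A $\mathbb Z$-constructible étale sheaf $\mathcal F$ on $Y$ consists of a finitely generated discrete $G_F$-module $M$ and, for each finite place $v$, a finitely generated discrete $G_v/I_v$-module $M_v$ with a $G_v$-map $M_v\to M$, which is bijective for almost all $v$. Put
$$L(\mathcal F,s)=\prod_v\det(1-\mathrm{Fr}_v\,Nv^{-s}\mid M_v\otimes\mathbb C)^{-1},$$
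so that $L(\mathbb Z,s)=\zeta_F(s)$.

**Theorem A.** *For every number field $F$ there are a Grothendieck topology $T_F$, an exact functor $\varphi_!$ from $\mathbb Z$-constructible sheaves on $Y$ to sheaves on $T_F$, a sheaf $\tilde{\mathbb R}$ of continuous real functions, and a class $\psi\in H^1(T_F,\tilde{\mathbb R})$, with the following properties. Write $H^q_c(Y,\mathcal F)$ and $H^q_c(Y,\mathcal F_{\mathbb R})$ for the cohomology of $\varphi_!\mathcal F$ and $\varphi_!\mathcal F\otimes\tilde{\mathbb R}$. For every $\mathcal F$:*

*a) $H^q_c(Y,\mathcal F)$ is finitely generated for all $q$, and is zero for $q>3$.*

*b) $H^q_c(Y,\mathcal F)\otimes\mathbb R\to H^q_c(Y,\mathcal F_{\mathbb R})$ is bijective for all $q$.*

*c) The complex $(H^*_c(Y,\mathcal F_{\mathbb R}),\cup\psi)$ is exact.*

*d) At $s=0$, the function $L(\mathcal F,s)$ has order $\sum_q(-1)^q q\operatorname{rank}H^q_c(Y,\mathcal F)$ and leading coefficient*
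$$L^*(\mathcal F,0)=(-1)^{\operatorname{rank}M^{G_F}}\chi(\mathcal F),$$
*where $\chi(\mathcal F)>0$ is Lichtenbaum's Euler characteristic (see §7).*

Lichtenbaum [L, Theorem 8.1] proved the formula for $\mathcal F=\mathbb Z$ in a topology built from Weil groups, under the hypothesis that the cohomology vanishes above degree 3. Flach [F] showed that this hypothesis fails for totally imaginary $F$. Later work has truncated the cohomology ([M1], [M2]), kept to real coefficients in characteristic zero ([FM]), or defined complexes without a topology. The formula for $\mathbb Z$-constructible sheaves is known in this last form ([Tr], [AM]).

The closest earlier work is Clausen's [C]. He refines the classifying space of the Weil group to a condensed homotopy type without the unwanted cohomology, and points out that this removes the need to truncate. Theorem A gives an ordinary Grothendieck topology which includes all the closed points of $\bar Y$ at once, and so carries all constructible sheaves.

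We first divide the Weil group by its archimedean circles, which makes the unwanted cohomology uniquely divisible (§2). From the resulting group $W_F$ we build a topos $\mathcal L_F$, a variant of Lichtenbaum's (§3). We then kill the higher cohomology with a Postnikov tower having compact homotopy groups (§5). This idea is Clausen's. The main additional point is Proposition 4.2, which makes the tower trivial at all closed points, continuously in the prime.

Some such step is unavoidable.

**Theorem B.** *Let $H$ be a locally compact group with a continuous open homomorphism to $W_F$. If the morphism of topoi $B_H\to\mathcal L_F$ factors through a topos $\mathcal E$, then $H^4(\mathcal E,\varphi_!\mathbb Z)$ has infinite rank.*

This applies to the Weil group and to any locally compact extension of it, such as the conjectural Langlands group.

Two remarks on the scope of these results:

1) The topologies $T_F$ are all pulled back from one construction over $\mathbb Q$. That construction involves choices, but the groups in Theorem A do not depend on them (Proposition 6.1).

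2) We do not prove Lichtenbaum's conjecture in higher dimension, nor the Galois-equivariant refinement of d), which would contain Stark's conjecture.

## §1. Cohomology of compact spaces and groups

Let $\mathcal T$ be the topos of condensed sets. These are the sheaves on compact Hausdorff spaces, of cardinality below a fixed large strong limit cardinal, for finite jointly surjective coverings. For a locally compact group $H$, let $B_H$ be the topos of objects of $\mathcal T$ with an $H$-action, and write $H^q(H,-)$ for its cohomology. Let $\tilde{\mathbb R}$ be the sheaf represented by $\mathbb R$, and put $E_{\mathbb R}=E\otimes\tilde{\mathbb R}$. We write $A^D$ for the Pontryagin dual of $A$.

We use the following facts ([Dy], [S, Lectures II and III]), in which $X$ is compact Hausdorff.

- **(C1)** Extremally disconnected spaces are projective generators of $\mathcal T$. Products of abelian sheaves are exact.
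- **(C2)** For a locally constant sheaf of discrete abelian groups on $X$, cohomology in $\mathcal T$ is ordinary sheaf cohomology. In particular it turns filtered inverse limits of compact spaces into direct limits, and it is unchanged on replacing $X$ by $X\times\mathbb R^j$.
- **(C3)** A real vector bundle on $X\times\mathbb R^j$ has no higher cohomology.

By the bar resolution, we recover the usual cohomology of a profinite group with discrete coefficients. The group $\mathbb R$ has no higher cohomology with discrete coefficients. For the groups of §2, cohomology with coefficients in a finite-dimensional real representation is computed by continuous cochains.

**Lemma 1.1.** *A tower $(A_n)$ of compact Hausdorff abelian group objects over $X$ has no higher inverse limits in $\mathcal T/X$.*

*Proof.* By (C1), it is enough to show that $1-\text{shift}$ is an epimorphism of the product of the $A_n$ over $X$. On each fibre its image is compact and dense. So it is a surjection of compact Hausdorff spaces. ∎

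We take simplicial objects of a topos up to local weak equivalence [J]. If $Z$ is one, then $H^q(Z,E)=\operatorname{Ext}^q(\mathbb Z[Z],E)$ is the set of homotopy classes of maps $Z\to K(E,q)$. The homotopy fibre of such a map is, locally on $Z$, the product of $Z$ with $K(E,q-1)$.

Call a compact abelian group *solenoidal* if its dual is a $\mathbb Q$-vector space of at most countable dimension.

**Lemma 1.2.** *Let $A$ be solenoidal, let $m\ge1$, and let $\pi:K(A,m)\to *$ be the projection. Let $S^*$ be the free graded-commutative $\mathbb Q$-algebra on $A^D$, placed in degree $m+1$. For a discrete abelian group $M$,*
$$\pi_*M=M,\qquad R^q\pi_*M=S^q\otimes M\quad(q>0).$$
*Moreover $R\pi_*\tilde{\mathbb R}=\tilde{\mathbb R}$.*

*Proof.* Let $P$ be extremally disconnected. The simplicial compact space $K(A,m)\times P$ is the inverse limit of the $K(T,m)\times P'$, where $T$ is a torus quotient of $A$ and $P'$ is a finite quotient of $P$. The realization of $K(T,m)$ is an ordinary Eilenberg–MacLane space $K(\pi_1T,m+1)$.

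The direct limit of the rational cohomology of these spaces is $S^*$. Their cohomology modulo a prime $\ell$ is generated, under products and Steenrod operations, by degree $m+1$. Since $A^D/\ell=0$, it dies in the limit in positive degrees. The first assertion follows from (C2) and universal coefficients.

For $\tilde{\mathbb R}$ and $m=1$, average cochains over $A$. The general case follows by induction, since $K(A,m+1)$ is the bar construction on $K(A,m)$. ∎

## §2. The reduced Weil group

Put $G=G_{\mathbb Q}$, and let $\mathsf W$ be the Weil group of $\mathbb Q$. Let $C_L$ be the idèle class group of a number field $L$, and let $\Sigma_L\subset C_L$ be the product of the unit circles at its complex places.

The kernel of the surjection $\mathsf W\to G$ is the inverse limit, under the surjective norm maps, of the identity components $C_L^0$ [T, §1.4]. Each $C_L^0$ is the product of $\mathbb R$, of $\Sigma_L$, and of $r_1(L)+r_2(L)-1$ copies of $\mathbb Q^D$ [AT, Chapter IX].

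**Definition 2.1.** The *reduced Weil group* is $W=\mathsf W/\varprojlim\Sigma_L$. We write $W_F$ for the preimage of $G_F$, $\nu:W\to\mathbb R$ for the logarithm of the absolute value, and $W_F^1$ for the kernel of $\nu$ on $W_F$.

Thus $W_F^{\rm ab}=C_F/\Sigma_F$. The idèles with component $e^{t/[L:\mathbb Q]}$ at every archimedean place are Galois invariant and compatible under norms. They give a central subgroup $\mathbb R\subset W$, and
$$W_F=W_F^1\times\mathbb R,\qquad 1\to D\to W_F^1\to G_F\to1 .$$
The group $D$ is solenoidal. Its dual $V$ is a discrete $G$-module of infinite dimension over $\mathbb Q$.

Choose Weil maps for the places of $\mathbb Q$. They embed in $W$ the local Weil groups $W_p$, and also $W_\infty=\mathbb R\times\operatorname{Gal}(\mathbb C/\mathbb R)$, the Weil group of $\mathbb R$ modulo its circle. On each of these groups $\nu$ is proper with cocompact image. So each is a closed cocompact subgroup of $W$.

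Intersecting conjugates with $W_F$ gives the local groups $W_v$ for the places $v$ of $F$. Put $I_v=W_v\cap W_F^1$ and $W_{\kappa(v)}=W_v/I_v$. For finite $v$, the group $I_v$ is the inertia group and $W_{\kappa(v)}\cong\mathbb Z$. For archimedean $v$, we have $W_v=\mathbb R\times G_v$ and $W_{\kappa(v)}=\mathbb R$.

By [L, Lemmas 3.1 and 3.7], $\mathsf W$ is an inverse limit of quotients in each of which almost all inertia groups die. Hence:

**(2.1)** *Every neighbourhood of $1$ in $W$ contains all conjugates of $I_p$ for almost all $p$.*

We need three facts from Galois cohomology.

- **(G1)** For finite $v$, the group $G_v$ has strict cohomological dimension 2 [NSW, 7.2.5].
- **(G2)** The map $H^q(G_F,M)\to\bigoplus_{v\text{ real}}H^q(G_v,M)$ is bijective for torsion $M$ and $q\ge3$ [Mi, I.4.10]. Passing to $M\otimes\mathbb Q/\mathbb Z$ shows that it is also bijective for torsion-free $M$ and $q\ge4$.
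- **(G3)** $H^3(G_F,\mathbb Z)=0$ [Mi, I.4.17].

**Lemma 2.2.** *a) Let $M$ be a discrete $G_v$-module. If $v$ is finite, then $H^q(W_v,M)=0$ for $q\ge3$. If $v$ is archimedean, then $H^q(W_v,M)=H^q(G_v,M)$ for all $q$.*

*b) Let $H$ be $W_F$, $W_v$ or $W_{\kappa(v)}$, and let $N$ be a finite-dimensional real representation of $H$ with finite image. Then $\cup\nu:N^H\to H^1(H,N)$ is bijective, and $H^q(H,N)=0$ for $q\ge2$.*

*Proof.* a) For finite $v$, compare the Hochschild–Serre spectral sequences for $I_v\subset W_v$ and $I_v\subset G_v$. The groups $H^q(I_v,M)$ are torsion for $q>0$, and $\mathbb Z$ and $\hat{\mathbb Z}$ have the same cohomology on discrete torsion $\hat{\mathbb Z}$-modules. The rows $q=0$ vanish above degree 2. So $H^q(W_v,M)=H^q(G_v,M)$ for $q\ge3$, and (G1) applies. The archimedean case follows from (C2).

b) The kernel of $\nu$ is compact, so we may replace $H$ by $\nu(H)$. This is either $\mathbb R$, acting trivially, or $\mathbb Z$, acting semisimply. Both cases are standard. ∎

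Suppose that a complex $\mathcal R$ of discrete $G_F$-modules in degrees $\ge0$ has $\mathcal R^0=M$, and that its cohomology modules $\mathcal R^q$ for $q>0$ are $\mathbb Q$-vector spaces. These have no higher Galois cohomology, so for $q\ge1$ there is an exact sequence
$$\cdots\to H^q(G_F,M)\to H^q(G_F,\mathcal R)\to(\mathcal R^q)^{G_F}\to H^{q+1}(G_F,M)\to\cdots\tag{2.2}$$

**Proposition 2.3.** *Let $\gamma:B_W\to B_G$ be the projection, and let $M$ be a discrete $G$-module. Then $\gamma_*M=M$, $R^{2k}\gamma_*M=\operatorname{Sym}^kV\otimes M$ for $k\ge1$, and the odd direct images vanish. Moreover*
$$H^3(W_F,\mathbb Z)=0,\qquad H^4(W_F,\mathbb Z)\otimes\mathbb Q=(\operatorname{Sym}^2V)^{G_F}.$$

*Proof.* The fibre of $\gamma$ is $B_{D\times\mathbb R}$. Apply Lemma 1.2 with $m=1$, and then (2.2) and (G3). ∎

## §3. The topos $\mathcal L_F$

We collect the Weil groups into one topological category, in the spirit of the Galois categories of [BGH].

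Let $\Omega$ be the one-point compactification of $\coprod_{p\le\infty}W/W_p$, and call the added point $\eta$. The group $W$ acts continuously on $\Omega$ and fixes $\eta$. The other orbits of $W_F$ are compact open sets $P_v\cong W_F/W_v$, one for each place $v$ of $F$. For $x\ne\eta$, let $I_x$ be the stabilizer of $x$ in $W_F^1$, and put $I_\eta=1$. By (2.1), the set $\{(x,i):i\in I_x\}$ is compact.

Define a category $\mathbf C$ with space of objects $\Omega$. An arrow $x\to y$ is a coset $wI_x\subset W_F$ such that $y=wx$ or $y=\eta$. Composition is multiplication.

Let $\mathbf C^1$ be the subcategory of arrows with $w\in W_F^1$. Its arrows form the quotient of a closed subset of $\Omega\times W_F^1\times\Omega$ by a closed equivalence relation, hence a compact Hausdorff space. The space of arrows of $\mathbf C$ is the product of this space with $\mathbb R$.

**Definition 3.1.** $\mathcal L_F$ is the topos of objects of $\mathcal T/\Omega$ with a covariant action of $\mathbf C$.

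The point $\eta$ is a subobject of the final object. It defines an open subtopos $j:B_{W_F}\to\mathcal L_F$, and we write $E_\eta=j^*E$. An inclusion $F\subset L$ induces a morphism $\mathcal L_L\to\mathcal L_F$. The homomorphism $\nu$ induces a morphism $\mathcal L_F\to B_{\mathbb R}$, and hence a class $\psi\in H^1(\mathcal L_F,\tilde{\mathbb R})$.

Let $\mathcal F=(M,M_v)$ be $\mathbb Z$-constructible, and put $M_v=0$ at archimedean places. Choose a finite set $S$ of places, containing the archimedean ones, outside which $M_v=M$. Let $\Omega_S=\Omega\setminus\bigcup_{v\in S}P_v$. We define $\varphi_!\mathcal F$ to be $\Omega_S\times M$ over $\Omega_S$, and $W_F\times^{W_v}M_v$ over $P_v$ for $v\in S$. Arrows act through $W_F$ and the maps $M_v\to M$.

This is independent of $S$, exact in $\mathcal F$, and locally constant on $\Omega$. We denote it simply by $\mathcal F$. The same recipe for constructible sheaves of sets gives a morphism from $\mathcal L_F$ to the étale topos of $\bar Y$.

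**Lemma 3.2.** *Let $E$ be an abelian sheaf on $\mathcal L_F$.*

*a) $R\Gamma(\mathcal L_F,E)$ is the cohomology of the nerve of $\mathbf C$, where the coefficients at a chain $x_0\to\dots\to x_k$ are $E_{x_k}$.*

*b) It is also the total complex of a cosimplicial complex with terms $R\Gamma(\mathbf C^1\times\mathbb R^n,E)$. If $E$ is discrete and locally constant on $\Omega$, it equals $R\Gamma(\mathbf C^1,E)$.*

*The same holds for the full subcategory on any closed $W_F$-stable subset of $\Omega$, and a) holds for $\mathbf C^1$.*

*Proof.* a) The forgetful functor to $\mathcal T/\Omega$ has a left adjoint $u_!$, the fibre product with the space of arrows. The objects $u_!P$, for $P$ extremally disconnected, are projective generators. Since $u_!$ preserves hypercoverings, $H^q(u_!X,E)=H^q(X,E)$.

Apply $u_!$ to the nerve. Over an object $y$ we obtain the nerve of the category of arrows into $y$, which the identity of $y$ contracts. So this is a resolution of the final object.

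b) Apply descent to the $\mathbb R$-torsor defined by $\nu$. The slice of $\mathcal L_F$ over its $(n+1)$-st power is the topos of $\mathbf C^1\times\mathbb R^n$. For discrete locally constant $E$, the cosimplicial complex is constant by (C2). ∎

## §4. Cohomology supported at the closed points

Define $K(E)$ by the triangle
$$K(E)\to R\Gamma(\mathcal L_F,E)\to R\Gamma(W_F,E_\eta)\to.\tag{4.1}$$
Define $K_v(E)$ and $K^S(E)$ in the same way from the full subcategories on $P_v\cup\{\eta\}$ and on $\Omega_S$. The nerve of $\mathbf C$ is obtained by gluing the nerves of these subcategories along the nerve of $W_F$. Therefore, for every finite $S$,
$$K(E)=\bigoplus_{v\in S}K_v(E)\ \oplus\ K^S(E).$$

Since $W_F$ is transitive on $P_v$, the topos attached to $P_v\cup\{\eta\}$ has the form used in [L, §4]. An object is a $W_{\kappa(v)}$-object $E_v$, a $W_F$-object $E_\eta$, and a $W_v$-map $E_v\to E_\eta$. The stalk of $Rj_*E_\eta$ at $v$ is $R\Gamma(I_v,E_\eta)$. So there is a triangle
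$$K_v(E)\to R\Gamma(W_{\kappa(v)},E_v)\to R\Gamma(W_v,E_\eta)\to,\tag{4.2}$$
and the $v$-component of the boundary map in (4.1) is induced by restriction to $W_v$.

**Proposition 4.1.** *The map $\bigoplus_vK_v(E)\to K(E)$ is an isomorphism for $E=\mathcal F$ and for $E=\mathcal F_{\mathbb R}$. If $\mathcal F$ has torsion-free stalks, it is an isomorphism for $E=\mathcal F_{\mathbb R}/\mathcal F$. For $S$ as in §3, we have $K^S(\mathcal F_{\mathbb R})=0$.*

*Proof.* For $E=\mathcal F$ we may compute on the nerve of $\mathbf C^1$, whose terms are compact. In each term, the chains with $x_0=\eta$ form a closed set. Its complement is the disjoint union of the compact open sets $\{x_0\in P_v\}$. By (C2), the relative cohomology is the compactly supported cohomology of this complement, which is the direct sum over $v$.

For $\mathcal F_{\mathbb R}$, work over $\Omega_S$. By (C3), the cohomology of $\mathbf C^1\times\mathbb R^n$ is computed by continuous cochains with values in $M_{\mathbb R}$. Put
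$$(hc)(x_0\to\dots\to x_{k-1})=\int_{W_F^1}w^{-1}c(x_0\to\dots\to x_{k-1}\xrightarrow{w}\eta)\,dw .$$
Invariance of Haar measure gives $hdc-dhc=(-1)^{k+1}c$ in degree $k\ge1$. So the cohomology is $C(\mathbb R^n,M_{\mathbb R}^{G_F})$, in degree zero. The same holds over $\{\eta\}$. Hence $K^S(\mathcal F_{\mathbb R})=0$ by Lemma 3.2, and its summands $K_v(\mathcal F_{\mathbb R})$, $v\notin S$, vanish too.

The case of $\mathcal F_{\mathbb R}/\mathcal F$ follows from these two. ∎

**Proposition 4.2.** *Let $N$ be a discrete $G_F$-module which is a $\mathbb Q$-vector space of at most countable dimension, and let $A=N^D$. Then $H^qK(j_!A)=0$ for $q\ge4$.*

*Proof.* The sheaf $j_!A$ is represented by the compact group object
$$(\Omega\times\{0\})\cup(\{\eta\}\times A)\subset\Omega\times A .$$
Indeed, this object has fibre $A$ over $\eta$, and it is covered by that fibre together with the zero section.

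Write $N$ as a union of finitely generated submodules $N_n$ with $N_n\subset2N_{n+1}$. Put $\Lambda_n=\operatorname{Hom}(N_n,\mathbb Z)$ and $A_n=N_n^D=\Lambda_{n,\mathbb R}/\Lambda_n$. Choose finite sets $S_n$ increasing to the set of all places, with $S_n$ containing the archimedean places and those ramified in $\Lambda_n$.

Let $\mathcal F_n$ have stalk $0$ on $S_n$ and stalk $\Lambda_n$ elsewhere, and put $E_n=\mathcal F_{n,\mathbb R}/\mathcal F_n$. The $E_n$ are compact group objects over $\Omega$, and their inverse limit is the group displayed above. By Lemma 1.1,
$$K(j_!A)=R\varprojlim K(E_n).$$

Let $q\ge3$. By (4.2) and Lemma 2.2 b),
$$H^qK_v(E_n)=H^{q-1}(W_v,A_n)=H^q(W_v,\Lambda_n).$$
By Lemma 2.2 a), this group is zero unless $v$ is real, and then it is killed by 2. The maps $\Lambda_{n+1}\to\Lambda_n$ are divisible by 2. By Proposition 4.1, the tower $H^qK(E_n)$ therefore has zero transition maps for all $q\ge3$. The $\varprojlim^1$ sequence finishes the proof. ∎

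## §5. The topology $T_F$

**Theorem 5.1.** *There is a simplicial object $Z$ of $\mathcal L_{\mathbb Q}$ whose pullback to each $\mathcal L_F$ has the following properties.*

*a) For every abelian sheaf $E$, the triangle (4.1) maps to a triangle*
$$K(E)\to R\Gamma(Z,E)\to R\Gamma(Z_\eta,E_\eta)\to,$$
*by the identity on $K(E)$.*

*b) For a discrete $G_F$-module $M$, the map $H^q(W_F,M)\to H^q(Z_\eta,M)$ is bijective for $q\le3$, and the map $H^q(G_F,M)\to H^q(Z_\eta,M)$ is bijective for $q\ge4$.*

*c) If $M$ is finitely generated, $H^q(W_F,M_{\mathbb R})\to H^q(Z_\eta,M_{\mathbb R})$ is bijective for all $q$.*

*Proof.* We first note that a) holds for any $Z$ which is weakly contractible on the closed complement of $\eta$. For then the cone of $\mathbb Z[Z]\to\mathbb Z$ is the extension by zero of its restriction to $\eta$, and a) follows by adjunction. This condition is preserved by pullback to $\mathcal L_F$.

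We construct a tower $\dots\to Z_2\to Z_1=*$ in $\mathcal L_{\mathbb Q}$. Each map $Z_{m+1}\to Z_m$ will have fibre $K(j_!A,m+1)$ for some solenoidal $A$. In particular a) will hold for each $Z_m$.

Let $\gamma_m$ be the projection from $Z_{m,\eta}$, through $B_W$, to $B_G$. We require that $R^q\gamma_{m*}M=\mathcal R_m^q\otimes M$ for discrete $M$, where:

- $\mathcal R_m^0=\mathbb Z$, $\mathcal R_m^1=0$, and $\mathcal R^2_m=V$ by pullback from $Z_1$;
- $\mathcal R^q_m=0$ for $3\le q\le m+2$;
- for $q>0$, $\mathcal R_m^q$ is a discrete $G$-module and a $\mathbb Q$-vector space of at most countable dimension.

For $m=1$ this is Proposition 2.3. Suppose $Z_m$ has been constructed. Put $N=\mathcal R_m^{m+3}$ and $A=N^D$, and choose $N_n$, $\Lambda_n$, $A_n$ as in Proposition 4.2.

By (2.2) and (G2), the map
$$H^{m+3}(Z_{m,\eta},\Lambda_n)\to\operatorname{Hom}_G(N_n,N)$$
has kernel and cokernel killed by 2. Its target is divisible, so it is surjective. Let $c_n$ be twice any lift of one half of the inclusion $N_n\subset N$. This does not depend on the lift, so the $c_n$ are compatible.

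By Lemmas 1.2 and 2.2, $H^q(Z_{m,\eta},\Lambda_{n,\mathbb R})=H^q(W,\Lambda_{n,\mathbb R})=0$ for $q\ge2$. So the Bockstein map identifies $(c_n)$ with an element of $\varprojlim H^{m+2}(Z_{m,\eta},A_n)$. By Lemma 1.1, this element comes from a class $k\in H^{m+2}(Z_{m,\eta},A)$.

By a), the obstruction to extending $k$ to $H^{m+2}(Z_m,j_!A)$ lies in $H^{m+3}K(j_!A)$. This group is zero by Proposition 4.2. Choose an extension, and let $Z_{m+1}$ be the homotopy fibre of the resulting map $Z_m\to K(j_!A,m+2)$.

Now consider the Leray spectral sequence of the map from the fibre of $\gamma_{m+1}$ to the fibre of $\gamma_m$. This is a principal fibration with fibre $K(A,m+1)$. By Lemma 1.2, its bottom row is $\mathcal R^*_m$. The next row is $\mathcal R_m^*\otimes N$, at height $m+2$, and all other rows have height at least $2m+4$.

The transgression $N\to\mathcal R^{m+3}_m$ sends a character of $A$ to the Bockstein of its value on $k$. By construction it is the identity, up to sign. Since $\mathcal R^1_m=0$, it follows that $\mathcal R^q_{m+1}=0$ for $3\le q\le m+3$, and nothing changes for $q\le2$. Every term of positive total degree is a discrete $\mathbb Q$-vector space of at most countable dimension. The same spectral sequence with coefficients $M$ gives the tensor product formula. This completes the induction.

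Let $Z$ be the homotopy limit of the tower. Evaluating on projective generators shows that the $Z_m$ are its Postnikov truncations. So $Z$ is simply connected, with homotopy sheaves of the form $j_!A$, and a) holds. In any fixed degree, $Z_\eta$ has the cohomology of $Z_{m,\eta}$ for large $m$. Hence b) follows from (2.2) and Proposition 2.3, and c) follows from Lemma 1.2. ∎

**Definition 5.2.** Choose a small generating full subcategory of $\mathcal L_F$ which is closed under fibre products and contains the terms $Z[k]$ of $Z$.

- An object of $T_F$ is an integer $k\ge0$ together with a map $U\to Z[k]$ in this subcategory.
- A morphism to $(k',U')$ is a simplicial operator $Z[k]\to Z[k']$ together with a map $U\to U'$ over it.
- A covering is a jointly epimorphic family over the identity operator.

This is the usual site of a simplicial object [De, §§5.1–5.2]. A sheaf $E$ on $\mathcal L_F$ gives the sheaf $(k,U)\mapsto E(U)$ on $T_F$. This functor is exact, and $H^q(T_F,E)=H^q(Z,E)$. We obtain $\varphi_!\mathcal F$, $\tilde{\mathbb R}$ and $\psi$ on $T_F$ in this way.

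## §6. Cohomology with compact support

If $M$ is unramified on a dense open subset $U\subset Y$, let $M_U$ be the sheaf with stalk $M$ on $U$ and stalk $0$ elsewhere. Every $\mathcal F$ lies in an exact sequence
$$0\to M_U\to\mathcal F\to\mathcal P\to0,\tag{6.1}$$
where $\mathcal P$ is supported at finitely many closed points. By Proposition 4.1 and Theorem 5.1 a), $R\Gamma_c(Y,\mathcal P)=\bigoplus_vR\Gamma(W_{\kappa(v)},\mathcal P_v)$, and likewise for $\mathcal P_{\mathbb R}$. So $\mathcal P$ satisfies a) and b) of Theorem A, with cohomology only in degrees 0 and 1.

**Proposition 6.1.** *We have $H^q_c(Y,\mathcal F)=H^q(\mathcal L_F,\mathcal F)$ for $q\le3$, and $H^q_c(Y,\mathcal F)=0$ for $q\ge4$. We have $H^q_c(Y,\mathcal F_{\mathbb R})=H^q(\mathcal L_F,\mathcal F_{\mathbb R})$ for all $q$.*

*Proof.* The two comparisons follow from Theorem 5.1 and the five lemma.

For $q\ge4$, Proposition 4.1 and Lemma 2.2 give
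$$H^qK(\mathcal F)=\bigoplus_{v\text{ real}}H^{q-1}(G_v,M).$$
Suppose that $M$ is finite or torsion-free. By Theorem 5.1 b) and (G2), the boundary map $H^q(Z_\eta,M)\to H^{q+1}K(\mathcal F)$ is bijective for $q\ge4$. Hence $H^q_c(Y,\mathcal F)=0$ for $q\ge5$, and $H^4_c(Y,\mathcal F)$ is a quotient of $\bigoplus_{v\text{ real}}H^3(G_v,M)$. This last group is zero when $M$ is a permutation module.

By (6.1) and the torsion filtration of $M$, the vanishing for $q\ge5$ holds for every $\mathcal F$. So $H^4_c$ is right exact. Finally, $M$ is a quotient of a permutation module unramified on $U$, so $H^4_c$ vanishes as well. ∎

**Proposition 6.2.** *For $S$ as in §3, let $h^q(\mathcal F)$ be the cohomology of the complex*
$$M_{\mathbb R}^{G_F}\oplus\bigoplus_{v\in S}M_{v,\mathbb R}^{G_v}\longrightarrow\bigoplus_{v\in S}M_{\mathbb R}^{G_v},$$
*placed in degrees 0 and 1. Then*
$$H^q_c(Y,\mathcal F_{\mathbb R})=h^q(\mathcal F)\ \oplus\ h^{q-1}(\mathcal F)\cup\psi,$$
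*compatibly with long exact sequences. In particular $\cup\psi$ is exact.*

*Proof.* Since $K^S(\mathcal F_{\mathbb R})=0$, the complex $R\Gamma(\mathcal L_F,\mathcal F_{\mathbb R})$ is the homotopy fibre of
$$R\Gamma(W_F,M_{\mathbb R})\oplus\bigoplus_{v\in S}R\Gamma(W_{\kappa(v)},M_{v,\mathbb R})\to\bigoplus_{v\in S}R\Gamma(W_v,M_{\mathbb R}).$$
This is a map of modules over $R\Gamma(B_{\mathbb R},\tilde{\mathbb R})$, whose cohomology is $\mathbb R\oplus\mathbb R\psi$. By Lemma 2.2 b), each term is naturally the free module on its $H^0$. The two-term complex of the statement is exact as a functor of $\mathcal F$, which gives the compatibility. ∎

The next computation follows [L, §§5–8] and gives the same groups. Let $S_\infty$ be the set of archimedean places. Let $\operatorname{Pic}^1(\bar Y)$ be the compact part of the Arakelov class group.

**Proposition 6.3.** *For $q=0,1,2,3$, the groups $H^q_c(Y,\mathbb Z)$ are*
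$$0,\qquad\mathbb Z^{S_\infty}/\mathbb Z,\qquad\operatorname{Pic}^1(\bar Y)^D,\qquad\mu(F)^D.$$
*The groups $H^q_c(Y,\tilde{\mathbb R})$ equal $\mathbb R^{S_\infty}/\mathbb R$ for $q=1,2$ and vanish otherwise, and $\cup\psi$ is the identity up to sign. The map from integral to real cohomology is the obvious inclusion in degree 1. In degree 2 its image is the lattice*
$$\Big\{(t_v):\ \sum_vt_v\log|u|_v\in\mathbb Z\ \text{ for all }u\in O_F^\times\Big\}.$$

*Proof.* Let $U_v$ be the group of elements of $F_v$ of absolute value 1, modulo its identity component. The sequence $0\to\mathbb Z\to\tilde{\mathbb R}\to S^1\to0$ and Lemma 2.2 give
$$H^2(W_F,\mathbb Z)=(C_F^1/\Sigma_F)^D,\qquad H^2(W_v,\mathbb Z)=U_v^D,$$
where $C_F^1$ is the norm-one subgroup. Also $H^1(W_F,\mathbb Z)=H^3(W_F,\mathbb Z)=0$.

By Proposition 4.1 and (4.2), the groups $H^qK(\mathbb Z)$ for $q=0,1,2,3$ are $0$, $\mathbb Z^{S_\infty}$, $0$ and $\bigoplus_vU_v^D$. This gives $H^0_c$ and $H^1_c$, and an exact sequence
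$$0\to H^2_c(Y,\mathbb Z)\to(C_F^1/\Sigma_F)^D\to\bigoplus_vU_v^D\to H^3_c(Y,\mathbb Z)\to0.$$
The middle map is dual to $\prod_vU_v\to C_F^1/\Sigma_F$, whose kernel is $\mu(F)$ and whose cokernel is $\operatorname{Pic}^1(\bar Y)$.

The real cohomology is given by Proposition 6.2. In degree 2, the vector $(t_v)$ is the class of the homomorphisms $t_v\log|\cdot|_v\in H^1(W_v,\tilde{\mathbb R})$. It comes from $H^2_c(Y,\mathbb Z)$ if and only if it dies with coefficients in $S^1$.

By Proposition 4.1, this happens if and only if there is a character of $C_F/\Sigma_F$ which is unramified at all finite places and has archimedean components $\exp(2\pi i\,t_v\log|\cdot|_v)$. The prescribed character of $\prod_{v\mid\infty}F_v^\times\times\prod_{v\nmid\infty}U_v$ descends to the open image of this group in $C_F$ exactly when it is trivial on $O_F^\times$. In that case it extends to $C_F$. ∎

By the unit theorem, this lattice has full rank, equal to the rank of $\operatorname{Pic}^1(\bar Y)^D$. So $\mathbb Z$ satisfies a) and b) of Theorem A.

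Let $\pi:\operatorname{Spec}O_L\to Y$ come from a finite extension. Restriction to $\mathcal L_L$, followed by evaluation at the identity coset, gives a map
$$R\Gamma(\mathcal L_F,\pi_*\mathbb Z)\to R\Gamma(\mathcal L_L,\mathbb Z).\tag{6.2}$$
Here, as always, the sheaves are extended by zero at infinity. The map is an isomorphism, by Shapiro's lemma applied to (4.1) and (4.2). The same holds with real coefficients, compatibly with $\psi$.

**Theorem 6.4.** *Parts a), b) and c) of Theorem A hold for every $\mathcal F$.*

*Proof.* Only finite generation and b) remain. By (6.1), we may take $\mathcal F=M_U$, where $M$ is a module over a finite quotient $\Gamma$ of $G_F$ unramified on $U$. Both assertions hold for $M=\mathbb Z[\Gamma]$, by (6.1), (6.2) and Proposition 6.3.

For general $M$, choose an exact sequence $0\to M'\to\mathbb Z[\Gamma]^a\to M\to0$. Finite generation follows by descending induction on $q$, for all $M$ at once.

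Let $Q(M)$ be the cone of $R\Gamma_c(Y,M_U)\otimes\mathbb R\to R\Gamma_c(Y,M_{U,\mathbb R})$. Then $H^qQ(M)=H^{q+1}Q(M')$. These groups vanish for $q>3$ and all modules, so they vanish for all $q$. ∎

## §7. Euler characteristics and $L$-functions at zero

Choose bases of the groups $H^q_c(Y,\mathcal F)$ modulo torsion. Let $\delta$ be the determinant of the exact complex $(H^*_c(Y,\mathcal F_{\mathbb R}),\cup\psi)$ in these bases [L, §7]. For a single isomorphism $B$ from degree $q$ to degree $q+1$, it is $(\det B)^{(-1)^q}$. Put
$$\chi(\mathcal F)=|\delta|^{-1}\prod_q|H^q_c(Y,\mathcal F)_{\rm tor}|^{(-1)^q},\qquad\rho(\mathcal F)=\sum_q(-1)^qq\operatorname{rank}H^q_c(Y,\mathcal F).$$

**Lemma 7.1.** *In short exact sequences, $\chi$ is multiplicative and $\rho$ is additive.*

*Proof.* The number $\chi(\mathcal F)$ compares the lattice $\det_{\mathbb Z}R\Gamma_c(Y,\mathcal F)$ with the trivialization of its real span given by $\psi$. The lattice is multiplicative in exact triangles.

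By Proposition 6.2, the trivialization cancels $\det h^*(\mathcal F)$ against the determinant of its shift by one. It is multiplicative, because the long exact sequence in real cohomology is the sum of the long exact sequence for $h^*$ and its shift. Similarly, $\rho=\dim h^1-\dim h^0$ is additive. ∎

**Theorem 7.2.** *Part d) of Theorem A holds for every $\mathcal F$.*

*Proof.* We reduce to permutation modules, as in [Tr] and [AM].

Let $h$, $R$ and $w$ be the class number, the regulator and the number of roots of unity of $F$. For $\mathcal F=\mathbb Z$, Proposition 6.3 shows that the torsion subgroups have orders $h$ in degree 2 and $w$ in degree 3. The matrix of $\cup\psi$ from degree 1 to degree 2 is $(\log|u_i|_v)$, for fundamental units $u_i$ and all archimedean places but one. Hence $\chi(\mathbb Z)=hR/w$ and $\rho(\mathbb Z)=r_1+r_2-1$. By the class number formula, these are $|\zeta_F^*(0)|$ and the order of $\zeta_F$ at $0$. By (6.2), the corresponding statement holds for every $\pi_*\mathbb Z$.

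Next let $\mathcal F$ be supported at $v$, with stalk the permutation module on a cycle of length $n$. Then $H^0_c=H^1_c=\mathbb Z$, and $\cup\psi$ is multiplication by $\pm n\log Nv$. This agrees with $L(\mathcal F,s)=(1-Nv^{-ns})^{-1}$.

By Lemma 7.1, the function
$$\epsilon(\mathcal F)=\Big(\rho(\mathcal F)-\operatorname{ord}_{s=0}L(\mathcal F,s),\ \log\chi(\mathcal F)-\log|L^*(\mathcal F,0)|\Big)\in\mathbb Z\oplus\mathbb R$$
is additive. For a finite group $\Gamma$, the map of Grothendieck groups $G_0(\mathbb Z[\Gamma])\to G_0(\mathbb Q[\Gamma])$ has finite kernel [Sw]. By Artin's induction theorem, every class in $G_0(\mathbb Z[\Gamma])$ therefore has a non-zero multiple which is a combination of permutation modules.

As $\mathbb Z\oplus\mathbb R$ is torsion-free, $\epsilon$ vanishes on all sheaves supported at closed points. It then vanishes on $M_U$ for permutation modules $M$, and hence for all $M$. By (6.1), it vanishes identically.

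It remains to find the sign. Put $m=\operatorname{rank}M^{G_F}$. The completed Artin $L$-function of $M\otimes\mathbb C$ is positive for real $s>1$, and has a pole of order exactly $m$ at $s=1$. It is invariant under $s\mapsto1-s$, because the root number of a real representation is $1$ [FQ]. So its sign for small $s>0$ is $(-1)^m$. It differs from $L(\mathcal F,s)$ by a power of the conductor, Gamma factors and finitely many Euler factors, all of which are positive for $s>0$. ∎

This completes the proof of Theorem A. If $f:X\to\operatorname{Spec}\mathbb Z$ is separated and quasi-finite, then $f_!\mathbb Z$ is $\mathbb Z$-constructible and $L(f_!\mathbb Z,s)=\zeta_X(s)$. So the theorem also gives $\zeta_X^*(0)$ for singular orders and their open subschemes.

## §8. Locally compact groups do not suffice

*Proof of Theorem B.* The group $H^5K(\varphi_!\mathbb Z)$ is torsion. By (4.1) and Proposition 2.3, the restriction map
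$$H^4(\mathcal L_F,\varphi_!\mathbb Z)\otimes\mathbb Q\to H^4(W_F,\mathbb Z)\otimes\mathbb Q=(\operatorname{Sym}^2V)^{G_F}$$
is therefore surjective. The pullback from $\mathcal L_F$ to $B_H$ passes through $\mathcal E$. So it is enough to show that $(\operatorname{Sym}^2V)^{G_F}$ has infinite-dimensional image in $H^4(H,\mathbb Z)\otimes\mathbb Q$.

Let $f:H\to W_F$ be the given homomorphism. By the Gleason–Yamabe theorem [MZ], $H$ has an open subgroup $H'$ with a compact normal subgroup $N$ such that $H'/N$ is a Lie group. The open subgroup $f(H')$ contains $D$, and $f(H')/f(N)$ is a Lie group. Hence $D/(D\cap f(N))$ is a finite-dimensional torus.

The identity component of $D\cap f(N)$ is $f(N^0)$. Its annihilator $V'\subset V$ therefore has finite dimension.

Let $B$ be the identity component of the centre of $N^0$. A compact connected group is the product of this subgroup with its commutator subgroup [HM, Theorem 9.24]. Since $D$ is abelian, $f(B)=f(N^0)$. So the map $V\to B^D$ has kernel $V'$. As $B$ is an inverse limit of tori, $H^4(B,\mathbb Z)\otimes\mathbb Q=\operatorname{Sym}^2(B^D\otimes\mathbb Q)$.

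The $G_F$-module $V$ is semisimple, and $V'$ lies in a finite-dimensional submodule. Let $V''$ be a $G_F$-stable complement to this submodule. Then $(\operatorname{Sym}^2V'')^{G_F}$ injects into $H^4(B,\mathbb Z)\otimes\mathbb Q$, and hence into $H^4(H,\mathbb Z)\otimes\mathbb Q$.

Finally, $V''$ is an infinite direct sum of non-zero rational representations of finite groups. Each of these has a non-zero invariant in its symmetric square. So $(\operatorname{Sym}^2V'')^{G_F}$ has infinite dimension. ∎
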